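\documentclass[12pt]{amsart}
\usepackage{amssymb,amscd}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Fq}{\overline{\mathbb F}_q}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\bE}{{\mathbf E}}
\newcommand{\hc}{\widehat{c}}
\newcommand{\Hbr}{H_{\mathrm{br}}}
\newcommand{\et}{\text{\'et}}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Uni}{Uni}
\DeclareMathOperator{\Har}{Har}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\hur}{hur}
\DeclareMathOperator{\ev}{ev}
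\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title[Regulators of flat bundles on singular varieties]
{Regulators of flat bundles have weight zero:\\ the case of arbitrary singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Reznikov proved that the Chern--Simons classes $\hc_p$, $p\geq2$, of a flat
bundle on a smooth projective variety are torsion. Iyer and Simpson extended
this to canonical extensions across a normal crossings divisor. We treat
complex varieties $X$ with arbitrary singularities. Modulo torsion, the classes
of any local system come from the \'etale cohomology of $X$ with constant
rational coefficients, which records only how the local branches of $X$ meet.
Hence they are torsion on every normal variety, while every regulator of
$K_{2p-1}(\Qb)$ occurs on some union of linear spaces. We also extend the
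classes of a locally unipotent local system across any boundary along which $X$
is normal, and prove that the extended classes have weight zero. The proof of
this last result is arithmetic and uses no harmonic metrics.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of the results}

A \emph{variety} will mean a reduced separated scheme of finite type over $\C$.
It may be singular, reducible and non-compact. We fix a connected variety $X$
and an integer $p\geq 2$, and put
$$n:=2p-1 .$$
A complex local system $L$ on $X$ has a Chern--Simons, or regulator, class
$\hc_p(L)\in H^n(X,\C/\Z)$. This class is torsion exactly when its image in
$$H^n(X,\C/\Q)=H^n(X,\Q)\otimes\C/\Q$$
is zero. For $X$ smooth and projective, Reznikov \cite{Re1} proved that it is
torsion, settling a conjecture of Bloch \cite{Bl}. Our aim is to find what takes
the place of this theorem when $X$ is singular.

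The answer involves two subspaces
$$\Hbr^n(X)\subset W_0H^n(X)\subset H^n(X,\Q).$$
The larger is the weight zero part of Deligne's mixed Hodge structure. The
smaller, which we call the \emph{branch cohomology}, is the image of
$H^n(X_{\et},\Q)$, \'etale cohomology with the discrete coefficients $\Q$. It
consists of the classes pulled back from a simplicial set describing how the
local branches of $X$ meet (\S\ref{branch}). It is zero if $X$ is normal, or
just unibranch at every point. The space $W_0H^n(X)$ can be nonzero for normal
$X$, for example for the Baily--Borel compactification of a Hilbert modular
variety of dimension $n$. Finally let $\Lambda_p\subset\C/\Q$ be the image of
the regulator on $K_n(\Qb)\otimes\Q$. By Borel's theorem it is nonzero.

\begin{theorem}\label{mainA}
(a) For every variety $X$ and every complex local system $L$ on $X$, the image
of $\hc_p(L)$ in $H^n(X,\C/\Q)$ lies in
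$$\Hbr^n(X)\otimes\Lambda_p .$$
In particular $\hc_p(L)$ is torsion if $X$ is normal or unibranch.

(b) For every $\lambda\in\Lambda_p$ there are a projective variety $X$, a local
system $L$ on $X$ and $a\in H_n(X,\Q)$ with
$\langle\hc_p(L),a\rangle=\lambda$.
\end{theorem}

If $L$ becomes semisimple on the normalization, we give an explicit cocycle for
its volume regulator (Proposition \ref{formula}).

Next let $U\subset X$ be a dense Zariski open subset, and assume that $X$ is
normal at each point of $D:=X-U$. Nothing else is assumed about $D$. A local
system $L$ on $U$ is \emph{locally unipotent} if each point of $X$ has a
neighborhood $N$ such that $L|_{N\cap U}$ is a successive extension of constant
local systems. For $X$ smooth and $D$ a normal crossings divisor, this is the
usual condition of unipotent monodromy at infinity.

\begin{theorem}\label{mainB}
A locally unipotent complex local system $L$ on $U$ has a canonical extended
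class $\hc_p(L/X)\in H^n(X,\C/\Z)$ restricting to $\hc_p(L)$ on $U$. If $X$ is
smooth and $D$ is a normal crossings divisor, this class lifts the Deligne Chern
class of the canonical extension. In all cases its image in $H^n(X,\C/\Q)$ lies
in
$$W_0H^n(X)\otimes\Lambda_p .$$
\end{theorem}

\begin{corollary}\label{maincor}
Suppose $X$ is projective, and let $L$ be a local system on $X$.

(a) The Deligne Chern class $c_p^{\cD}(L\otimes\cO_X)$ is torsion if and only
if $\hc_p(L)$ is torsion. Thus Bloch's conjecture holds on all normal projective
varieties, and fails in every degree $p\geq2$ on some singular ones.

(b) Both classes are torsion if $X$ has Du Bois singularities and is a fiber of
a flat projective family over a smooth curve whose general fiber is normal.

(c) If $X$ has rational singularities, the extended class of every locally
unipotent local system on a dense open subset of $X$ is torsion.
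\end{corollary}

\subsection{Two obstacles}
For projective $X$, applying Reznikov's theorem on a resolution only places the
class in $W_{n-1}H^n(X)\otimes\C/\Q$. Two things stand in the way of going
further.

\textbf{(A) Harmonic metrics do not glue.}
The harmonic metrics of a semisimple local system on the different branches of
$X$ need not agree where the branches meet. Moreover the local system may fail
to be semisimple on the branches, and its semisimplifications need not glue.

We deal with the first point by interpolating between the metrics. On a normal
variety the harmonic metrics of a local system form a convex cone. For any
family in this cone, the form defining the volume regulator is pulled back from
the parameter space (Lemma \ref{keyform}). We deal with the second point by
applying this identity to the whole $K$--theory spectrum of the category of
local systems, where d\'evissage replaces semisimplification in a functorial way
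(Proposition \ref{square}).

\textbf{(B) There is no local model at a singular boundary.}
The constructions of Iyer and Simpson use the commuting monodromy logarithms of
a normal crossings divisor. At a singular point the local fundamental group can
be highly non-commutative, and these constructions are not available.

Here d\'evissage again supplies the definition, and we prove the vanishing by
reducing $L$ modulo primes $q$. The classes of local systems over $\Fq$ are
rigid, so they take a number of values that is bounded independently of $q$. The
Galois group of a field of definition of $X$ permutes these values. Frobenius
weights then bound their orders on cycles orthogonal to $W_0$, uniformly in $q$.
On the other hand, an element of infinite order in $K_n$ of a number field has
reductions of unbounded order.

\subsection{Earlier work}
Reznikov treated smooth projective varieties in \cite{Re1} and smooth
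quasi--projective ones in \cite[\S6.1]{Re2}. Iyer and Simpson proved torsion for
canonical extensions on smooth varieties, along a smooth divisor \cite{IS1}, two
transversal divisors \cite{IS2}, and any simple normal crossings divisor
\cite{IS3}. They define the extended classes in $K$--theory by deforming a
filtered bundle to its associated graded. Our \S\ref{extended} is a version of
that idea which needs no choice of filtrations.

The reduction to number fields, the use of Borel's theorem and the trace
identity for a single harmonic metric are Reznikov's. It is well known that
harmonic theory descends to normal varieties; see \cite{ADH,BBT,Le}. In
particular the normal projective case of Theorem \ref{mainA} can also be
obtained by combining Reznikov's argument with the circle invariance noted by
Lerer \cite{Le}. Reduction of flat bundles modulo primes goes back to Deligne
and Sullivan \cite{DS}. The Galois action on local systems with finite
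coefficients is a basic tool of de Jong and Esnault \cite{dJE}, and Pan and
Petrov \cite{PP} study the arithmetic of characteristic classes of \'etale local
systems. Detection of $K$--theory classes by reduction is taken from
\cite{BGK,Ba}.

\subsection{Outline}
\S\ref{extended} constructs the extended classes and reduces both theorems to
number fields. \S\ref{branch} describes the branch cohomology.
\S\S\ref{harmonic}--\ref{volume} deal with (A), and \S\ref{modq} with (B). The
results above are proved in \S\ref{proofs}. \S\ref{comparison} gives the
explicit cocycle and compares the two methods. Three standard verifications are
written out in the appendix.

We write $K(-)$ for the connective $K$--theory spectrum, and $E^T$ for the
spectrum of maps from a space $T$ to a spectrum $E$. Limits and colimits of
spaces and spectra are homotopy limits and colimits. The Hurewicz map is denoted
by $\hur$.

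\section{The extended classes}\label{extended}

\subsection{D\'evissage at the boundary}
Let $R$ be a field or a Dedekind domain. For a locally contractible space $T$,
let $\Loc_R(T)$ be the exact category of local systems of finitely generated
projective $R$--modules. Taking fibers defines a map
$$\ev:K(\Loc_RT)\longrightarrow K(R)^T ,$$
natural in $T$ and $R$. The class $[L]\in\pi_0K(R)^T$ of a local system is its
usual classifying map to $K_0(R)\times BGL(R)^+$.

For connected $T$, let $\Uni_R(T)\subset\Loc_R(T)$ consist of the objects killed
by a power of the augmentation ideal of $R[\pi_1T]$. By Quillen's d\'evissage
(Lemma \ref{devissage}), the inclusion of the constant local systems induces an
equivalence
\begin{equation}\label{dev}
K(R)\xrightarrow{\ \sim\ }K(\Uni_RT).
\end{equation}

Let $(X,U)$ be as in Theorem \ref{mainB}; the case $U=X$ is allowed. Triangulate
a compactification of $X$ so that the complements of $X$ and of $U$ are
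subcomplexes. Let $P$ be the finite set of open simplices $\sigma$ lying in $X$,
ordered by inclusion of their open stars $N_\sigma\subset X$. The stars are
contractible and $X\simeq\operatorname{colim}_PN_\sigma$. Since $X$ is normal
along $D$, the sets $U$ and $N_\sigma^*:=N_\sigma\cap U$ are connected.
Homotheties centered at a point of $\sigma$ move $N_\sigma^*$ within itself into
arbitrarily small neighborhoods of that point. So $L$ is locally unipotent if
and only if $L|_{N_\sigma^*}\in\Uni_R(N_\sigma^*)$ for all $\sigma$. We take
this as the definition when $R$ is a Dedekind domain.

The restrictions of such an $L$ define a point of
$$\lim_P K(\Uni_RN_\sigma^*)\;\simeq\;\lim_PK(R)\;=\;K(R)^X,$$
hence a class
$$[L/X]\in\pi_0K(R)^X .$$
It is compatible with ring homomorphisms, restricts to $[L]$ on $U$, and equals
$[L]$ if $U=X$. It does not depend on the triangulation. Indeed, consider the
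presheaf sending an open set $N$ to the $K$--theory of locally unipotent local
systems on $N\cap U$. By \eqref{dev} its sheafification is the constant sheaf
$K(R)$, and $[L/X]$ is the global section defined by $L$.

For $R=\C$ we define $\hc_p(L/X)$ as the pullback under $[L/X]$ of the universal
class in $H^n(BGL(\C)^+,\C/\Z)$. One may use either the Cheeger--Simons class
\cite{CS} or Beilinson's class \cite{Be}, since only the following two standard
properties will matter.
\begin{itemize}
\item[(R1)] Modulo torsion the class is additive on direct sums. It is therefore
induced by a map of spectra $K(\C)\to\Sigma^nH(\C/\Q)$. We write
$r_p:K_n(\C)\to\C/\Q$ for the map on $\pi_n$.
\item[(R2)] If $C$ is a smooth connected affine complex curve and
$\xi\in K_n(\cO(C))$, then $r_p(x^*\xi)$ does not depend on $x\in C$. This is
rigidity, and it needs $p\geq2$.
\end{itemize}
In statements about Deligne cohomology we use Beilinson's class, and identify
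$\C/\Z$ with $\C/\Z(p)$. By definition it is the Deligne Chern class of the
tautological bundle on the classifying space of the discrete group $GL_r(\C)$.
So for any local system on $X$, the class $\hc_p(L)$ lifts
$c_p^{\cD}(L\otimes\cO_X)$; for singular $X$ Deligne cohomology is computed on a
smooth proper hypercover.

\begin{proposition}\label{deligne}
If $X$ is smooth and $D$ is a normal crossings divisor, then $\hc_p(L/X)$ maps
to the Chern class of the canonical extension $\overline E$ in the analytic
Deligne cohomology $H^{2p}(X,\Z(p)_{\cD})$.
\end{proposition}
\begin{proof}
The canonical extension is an exact functor from $\Uni_\C(N_\sigma^*)$ to
holomorphic vector bundles on $N_\sigma$, compatible with restriction. By
Gillet's construction \cite{Gi}, the Chern class is a map of presheaves of
spaces, from the $K$--theory of vector bundles to the Eilenberg--MacLane object
of $\Z(p)_{\cD}[2p]$. Compose the two and take the limit over $P$. The point
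defined by $L$ goes to $c_p^{\cD}(\overline E)$. A constant local system $V$
extends to $V\otimes\cO$, so under \eqref{dev} the composite is the universal
class on $K(\C)$ followed by $\C/\Z(p)[-1]\to\Z(p)_{\cD}$.
\end{proof}

\subsection{Reduction to number fields}
For a stable homotopy class $\alpha\in\pi_n^s(X_+)$ put
$$\xi_\alpha(L):=[L/X]\circ\alpha\in K_n(R).$$
The classes $\hur(\alpha)$ form a subgroup of finite index in $H_n(X,\Z)$. For
$R=\C$, property (R1) gives
\begin{equation}\label{period}
\langle\hc_p(L/X),\hur(\alpha)\rangle=r_p(\xi_\alpha(L))\quad\text{in }\C/\Q .
\end{equation}

Let $\Sigma_r\subset\Hom(\pi_1U,GL_r)$ be the closed subscheme defined by
$$(\rho(\gamma_1)-1)\cdots(\rho(\gamma_r)-1)=0$$
for all $\sigma\in P$ and all $\gamma_1,\dots,\gamma_r$ in the image of
$\pi_1(N_\sigma^*)$. It is of finite type over $\Z$, because $\pi_1U$ is
finitely generated. Its $R$--points are the locally unipotent local systems with
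fiber $R^r$. We shall use twice that, over an algebraically closed field, two
points of one connected component of $\Sigma_r$ can be joined by a chain of
images of smooth connected affine curves.

\begin{lemma}\label{numberfield}
Let $S\subset H^n(X,\Q)$ be a subspace. Suppose that $\xi_\alpha(L)$ is torsion
whenever $\hur(\alpha)$ annihilates $S$ and $L$ is a locally unipotent local
system over a number field. Then, for every locally unipotent complex local
system $L$, the image of $\hc_p(L/X)$ in $H^n(X,\C/\Q)$ lies in
$S\otimes\Lambda_p$.
\end{lemma}
\begin{proof}
By \eqref{period} and (R2), this image is constant on the connected components
of $\Sigma_r\otimes\C$. Each component contains a point defined over a number
field. For such a point, \eqref{period} shows that the corresponding
homomorphism $H_n(X,\Q)\to\C/\Q$ takes values in $\Lambda_p$ and vanishes on the
annihilator of $S$.
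\end{proof}

\section{The branch complex}\label{branch}

By Lemma \ref{hypercover} we can choose maps of simplicial varieties
\begin{equation}\label{hyper}
Z_\bullet\longrightarrow X_\bullet\longrightarrow X
\end{equation}
with the following properties. The simplicial variety $X_\bullet$ is a
hypercover of $X$ for finite surjective maps, all $X_k$ are normal, and $X_0$ is
the normalization of $X$. The simplicial variety $Z_\bullet$ is a hypercover of
$X$ for proper surjective maps, and all $Z_k$ are smooth and quasi--projective.
By cohomological descent \cite[\S5.3]{De}, the realizations $|Z_\bullet|$ and
$|X_\bullet|$ have the same cohomology as $X$. We call the simplicial set
$\pi_0X_\bullet$ the \emph{branch complex}.

\begin{lemma}\label{branchlemma}
The image of $H^n(\pi_0X_\bullet,\Q)\to H^n(|X_\bullet|,\Q)=H^n(X,\Q)$ is
$\Hbr^n(X)$. It is contained in $W_0H^n(X)$, and it is zero if $X$ is unibranch.
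\end{lemma}
\begin{proof}
Direct image under a finite map is exact on abelian \'etale sheaves and commutes
with base change. So cohomological descent along $X_\bullet\to X$ holds for the
\'etale sheaf $\Q$. For $Y$ normal, $H^i(Y_{\et},\Q)=0$ when $i>0$
\cite[(2.1)]{Den}. Hence $H^n(X_{\et},\Q)=H^n(\pi_0X_\bullet,\Q)$, compatibly
with the maps to singular cohomology. The map $X_\bullet\to\pi_0X_\bullet$ is a
morphism to a simplicial variety of dimension zero, whose cohomology has weight
zero. If $X$ is unibranch, its normalization is a universal homeomorphism and so
induces an isomorphism on \'etale cohomology.
\end{proof}

\section{Harmonic metrics on normal varieties}\label{harmonic}

In this section and the next, local systems have complex coefficients. On a
smooth quasi--projective variety, \emph{harmonic metric} will mean a tame pure
imaginary pluriharmonic metric. We use the following theorem of Corlette,
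Jost--Zuo and Mochizuki; see \cite[Theorem 1.1 and \S\S3, 7]{Mo}.

\begin{theorem}\label{mochizuki}
Let $V$ be a local system on a smooth connected quasi--projective variety.

(a) $V$ has a harmonic metric if and only if it is semisimple.

(b) Write a semisimple $V$ as $\bigoplus_aV_a\otimes M_a$, with the $V_a$ simple
and pairwise non-isomorphic and the $M_a$ vector spaces. Fix a harmonic metric
$h_a$ on each $V_a$. Then the harmonic metrics on $V$ are exactly the orthogonal
sums $\bigoplus_ah_a\otimes g_a$, with $g_a$ a hermitian metric on $M_a$.

(c) Harmonic metrics pull back to harmonic metrics under morphisms of smooth
quasi--projective varieties.
\end{theorem}

On a normal variety $Y$, call a continuous hermitian metric on a local system
\emph{harmonic} if its pullback under every morphism $Z\to Y$, with $Z$ smooth
and quasi--projective, is harmonic.

\begin{lemma}\label{normalharmonic}
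Theorem \ref{mochizuki} holds with normal varieties in place of smooth
quasi--projective ones.
\end{lemma}
\begin{proof}
Part (c) is clear from the definition. Let $Y$ be normal and connected, and
choose a proper birational map $\pi:\widetilde Y\to Y$ with $\widetilde Y$
smooth and quasi--projective. The fibers of $\pi$ are connected and
$\pi_1\widetilde Y\to\pi_1Y$ is surjective. So $V$ is semisimple if and only if
$\pi^*V$ is, and $\pi^*$ preserves the decomposition in (b). It therefore
suffices to show that each harmonic metric $\tilde h$ on $\pi^*V$ descends to a
harmonic metric on $V$.

On a resolution of an irreducible component of a fiber $\pi^{-1}(y)$, the local
system is constant, so the pullback of $\tilde h$ is constant by (c) and (b). As
the fiber is connected, $\tilde h$ defines one metric $h(y)$ on $V_y$. The
metric $h$ is continuous because $\pi$ is proper.

Let $f:Z\to Y$ with $Z$ smooth, connected and quasi--projective. Choose a proper
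surjective generically finite map $e:Z'\to Z$, with $Z'$ of the same kind, such
that $fe$ lifts to $\widetilde Y$. Then $e^*f^*h$ is harmonic, so $e^*f^*V$ is
semisimple. The image of $\pi_1Z'$ has finite index in $\pi_1Z$, so $f^*V$ is
semisimple and has a harmonic metric $k$. Write $f^*h=k(s\,\cdot,\cdot)$. By (b)
the endomorphism $e^*s$ is flat. Thus, in a local flat frame, $s$ is continuous
and takes locally finitely many values, and so $s$ is flat. Hence $f^*h$ is the
transform of $k$ by the flat automorphism $s^{1/2}$, and is harmonic.
\end{proof}

In particular, pullback along any morphism of normal varieties preserves
semisimplicity. For semisimple $V$, the set $\Har(V)$ of harmonic metrics is a
nonempty open convex cone in a finite-dimensional real vector space, by (b).
Pullback and orthogonal sum are restrictions of linear maps.

For a smooth metric $h$ on a local system over a manifold, written as a matrix
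in a local flat frame, put
$$\beta(h):=\Tr\big((h^{-1}dh)^n\big).$$
This is a well-defined closed $n$--form, additive for orthogonal sums.

\begin{lemma}\label{keyform}
Let $V$ be a semisimple local system on a connected normal variety $Y$, and let
$h:\Delta^m\to\Har(V)$ be smooth.

(a) For $y\in Y$, let $h(y)$ be the resulting family of metrics on the vector
space $V_y$. The form $\beta(h(y))$ on $\Delta^m$ does not depend on $y$.

(b) Let $f:Z\to Y$ with $Z$ smooth and quasi--projective, and regard $f^*h$ as
a metric over $Z\times\Delta^m$. Then $\beta(f^*h)$ is the pullback of
$\beta(h(y))$ from $\Delta^m$.
\end{lemma}
\begin{proof}
First consider any tensor product $h'\otimes h''$. Its form $h^{-1}dh$ is $u+v$,
where $u=h'^{-1}dh'\otimes1$ and $v=1\otimes h''^{-1}dh''$ anticommute. So
$(u+v)^n=(u+v)(u^2+v^2)^{p-1}$. The trace of $u^iv^j$ is the product of the
traces on the two factors, and a positive even power of a matrix of $1$--forms
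has trace zero. Since $n$ is odd, only $u^n$ and $v^n$ contribute:
$$\beta(h'\otimes h'')=\rk(h'')\,\beta(h')+\rk(h')\,\beta(h'').$$

Now write $h_t=\bigoplus_ah_a\otimes g_a(t)$ for $t\in\Delta^m$. The formula
gives $\beta(h(y))=\sum_a\rk(V_a)\beta(g_a)$, which proves (a). It also gives
$$\beta(f^*h)=\sum_a\dim(M_a)\,\beta(f^*h_a)+\sum_a\rk(V_a)\,\beta(g_a).$$
It remains to see that $\beta(k)=0$ for a pluriharmonic metric $k$, which is
Reznikov's observation. We have $k^{-1}dk=-2(\theta+\theta^\dagger)$, where the
Higgs field satisfies
$\theta\wedge\theta=\theta^\dagger\wedge\theta^\dagger=0$. Therefore
$$(\theta+\theta^\dagger)^n=(\theta\theta^\dagger)^{p-1}\theta+
(\theta^\dagger\theta)^{p-1}\theta^\dagger .$$
As $p\geq2$, both terms have trace zero by cyclic invariance.
\end{proof}

\section{The volume regulator on the $K$--theory of local systems}\label{volume}

Put $\bE:=\Sigma^nH\C$. As a model for $\Omega^\infty\bE$ we use the simplicial
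abelian group $A$ whose $m$--simplices are the closed complex $n$--forms on
$\Delta^m$.

For a normal variety $Y$, let $\cM(Y)$ be the following simplicial groupoid. The
objects of $\cM(Y)_m$ are pairs $(V,h)$, with $V$ a semisimple local system on
$Y$ and $h:\Delta^m\to\Har(V)$ smooth. The morphisms are the isomorphisms of
local systems that respect $h$. Orthogonal sum makes $\cM(Y)$ symmetric
monoidal, and it is contravariant in $Y$ by Lemma \ref{normalharmonic}.

\begin{lemma}\label{groupcompletion}
The group completion of $|\cM(Y)|$ is $K(\Loc_\C Y)$, naturally in $Y$.
\end{lemma}
\begin{proof}
Forgetting $h$ maps $|\cM(Y)|$ to the groupoid of semisimple local systems. The
homotopy fiber over $V$ is the smooth singular complex of the convex set
$\Har(V)$, so this map is an equivalence. Exact sequences of semisimple local
systems split, so the group completion of this groupoid is the $K$--theory of
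the category of semisimple local systems. By d\'evissage \cite[\S5]{Q1}, its
inclusion in $\Loc_\C Y$ is an equivalence on $K$--theory. All these maps are
natural.
\end{proof}

By Lemma \ref{keyform}(a), sending $(V,h)$ to $\beta(h(y))$, for one point $y$
in each component of $Y$, defines a simplicial map
\begin{equation}\label{BY}
\cM(Y)\longrightarrow A^{\pi_0Y}.
\end{equation}
It is invariant under isomorphisms, additive and natural in $Y$. Passing to
group completions, we obtain a natural map of spectra
$$B_Y:K(\Loc_\C Y)\longrightarrow\bE^{\pi_0Y}.$$
When $Y$ is a point, every metric is harmonic, and we write $b:K(\C)\to\bE$ for
this map. On the classifying space of the discrete group $GL_r(\C)$ it is the
class of the invariant form $\beta$ on $GL_r(\C)/U(r)$. So, up to a nonzero
constant, $b$ is the volume regulator of Borel. His theorem \cite{Bo} says that
for a number field $F$ the map
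\begin{equation}\label{borel}
K_n(F)\otimes\Q\longrightarrow\prod_{\iota:F\to\C}\C,\qquad
\xi\longmapsto\big(b(\iota_*\xi)\big)_\iota ,
\end{equation}
is injective. For a local system $L$ on a space $T$, put
$b(L):=b\circ[L]\in H^n(T,\C)$.

\begin{proposition}\label{square}
For a morphism $f:Z\to Y$ from a smooth quasi--projective variety to a normal
variety, there is a commutative square of spectra, natural in $f$:
$$
\begin{CD}
K(\Loc_\C Y) @>{B_Y}>> \bE^{\pi_0Y}\\
@V{\ev\circ f^*}VV @VVV\\
K(\C)^Z @>{b}>> \bE^Z .
\end{CD}
$$
The right vertical map is induced by $Z\to\pi_0Y$.
\end{proposition}
\begin{proof}
Let $\Sing Z$ be the smooth singular complex. Define a simplicial functor
$$\Sing Z\times\cM(Y)\longrightarrow\cM(\mathrm{pt})$$
as follows. To $s:\Delta^m\to Z$ and $(V,h)\in\cM(Y)_m$ it assigns the vector
space $\Gamma(\Delta^m,s^*f^*V)$ with the family of metrics
$t\mapsto h_t(fs(t))$. It is symmetric monoidal in the second variable, and
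after forgetting metrics it takes fibers of $f^*V$. So it induces $\ev\circ f^*$
on group completions.

The form $\beta$ of this family is the pullback of $\beta(f^*h)$ along
$(s,\mathrm{id}):\Delta^m\to Z\times\Delta^m$. By Lemma \ref{keyform}(b) it
equals the value of \eqref{BY} on the component of $Y$ containing the image of
$fs$. Hence the two ways around the square are induced by the \emph{same}
additive map from $\cM(Y)$ to the simplicial abelian group
$\operatorname{Map}(\Sing Z,A)$. This is an equality of maps, valid for all $f$,
so the square commutes naturally. Now apply Lemma \ref{groupcompletion}.
\end{proof}

\begin{corollary}\label{volumebranch}
For every local system $L$ on $X$, the class $b(L)$ lies in
$\Hbr^n(X)\otimes\C$.
\end{corollary}
\begin{proof}
Apply Proposition \ref{square} to the maps $Z_k\to X_k$ of \eqref{hyper}, and
take the limit over the simplex category. The pullbacks of $L$ define a point of
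$\lim_kK(\Loc_\C X_k)$. Going down and then across, this point gives $b(L)$ in
$H^n(|Z_\bullet|,\C)=H^n(X,\C)$. Going across, it gives a class in
$\pi_0\lim_k\bE^{\pi_0X_k}=H^n(\pi_0X_\bullet,\C)$. So $b(L)$ is the pullback of
the latter class, and Lemma \ref{branchlemma} applies.
\end{proof}

\section{Local systems modulo $q$ and Frobenius weights}\label{modq}

We return to a pair $(X,U)$ as in Theorem \ref{mainB}. Nothing from
\S\S\ref{harmonic}--\ref{volume} is used here. Fix a rank $r$ and an odd prime
$\ell$. The letter $q$ denotes a prime different from $\ell$.

An automorphism of the field $\C$ that fixes a field of definition of $(X,U)$
induces an automorphism of the scheme $X$ preserving $U$. By comparison with
\'etale cohomology, it acts on the cohomology of $X$ with coefficients in
$\Q_\ell$ and in $\Q_\ell/\Z_\ell$.

\begin{lemma}\label{weights}
There is such an automorphism $\varphi$ which preserves
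$W_0H^n(X)\otimes\Q_\ell$ and has no root of unity as an eigenvalue on
$(H^n(X,\Q)/W_0)\otimes\Q_\ell$.
\end{lemma}
\begin{proof}
The weight filtration comes from a spectral sequence attached to a smooth proper
hypercover with a normal crossings compactification \cite[\S\S8.1--8.2]{De}. The
same spectral sequence exists $\ell$--adically. It presents
$\mathrm{Gr}^W_wH^n(X)$ as a subquotient of a finite sum of groups
$H^i(Y)(-j)$, with $Y$ smooth projective and $i+2j=w$. The finitely many
varieties and maps involved are defined over a finitely generated field $k$.
Choose a closed point of a model of $k$, of residue characteristic different
from $\ell$, at which these $Y$ have good reduction. Let $\varphi$ be an
extension to $\C$ of a Frobenius element at this point. If the residue field has
$Q$ elements, then by the Weil conjectures \cite{DeW} the eigenvalues on
$\mathrm{Gr}^W_w$ have absolute value $Q^{\pm w/2}$.
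\end{proof}

For $u\in H^n(K(\Fq),\Q_\ell/\Z_\ell)$, a cohomology class of the spectrum, and
$L\in\Sigma_r(\Fq)$, put
$$u(L):=[L/X]^*u\in H^n(X,\Q_\ell/\Z_\ell).$$

\begin{lemma}[Galois stability]\label{galois}
For every $L\in\Sigma_r(\Fq)$ there is $L'\in\Sigma_r(\Fq)$ with
$\varphi^*u(L)=u(L')$.
\end{lemma}
\begin{proof}
The monodromy group $G\subset GL_r(\Fq)$ of $L$ is finite. Let $U'\to U$ be the
associated finite \'etale $G$--cover, and let $X'$ be the integral closure of
$X$ in $U'$. Then $X'$ is finite over $X$ and normal along the preimage of $D$,
and $X'/G=X$. The stabilizers of the points of $X'$ are the local monodromy
groups of $L$. A finite subgroup of $GL_r(\Fq)$ is unipotent if and only if it
is a $q$--group. So local unipotence means that all stabilizers are $q$--groups.

Let $\cX$ be the homotopy quotient of $X'$ by $G$, with its maps $\pi:\cX\to X$
and $\psi:\cX\to BG$. Let $V$ be the tautological local system on $BG$. We claim
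that
\begin{equation}\label{orbifold}
\pi^*[L/X]=[\psi^*V]\quad\text{in }\pi_0K(\Fq)^{\cX}.
\end{equation}
Put $\cX_\sigma:=\pi^{-1}N_\sigma$. By the normality of $X'$ along the boundary,
$\cX_\sigma$ is connected and $\pi_1N_\sigma^*\to\pi_1\cX_\sigma$ is surjective.
So $\psi^*V$ is unipotent on $\cX_\sigma$. By \eqref{dev}, both maps in
$$K(\Fq)\longrightarrow K(\Uni_{\Fq}\cX_\sigma)\longrightarrow
K(\Uni_{\Fq}N_\sigma^*)$$
are equivalences. Thus the point of
$\lim_PK(\Uni_{\Fq}\cX_\sigma)\simeq K(\Fq)^X$ defined by $\psi^*V$ is $[L/X]$.
Apply $\ev$ on each $\cX_\sigma$ and pass to the limit. The resulting map
$K(\Fq)^X\to K(\Fq)^{\cX}$ is $\pi^*$, because $\ev$ takes constant local
systems to constant maps. This proves \eqref{orbifold}.

Since the stabilizers have order prime to $\ell$, the map $\pi^*$ is an
isomorphism on cohomology with coefficients in $\Q_\ell/\Z_\ell$. By
\eqref{orbifold}, $u(L)$ is therefore characterized by
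$$\pi^*u(L)=\psi^*\big([V]^*u\big).$$
This is an equation in the \'etale cohomology of the simplicial scheme
$G^\bullet\times X'$, and $[V]^*u$ depends only on $u$ and on the subgroup
$G\subset GL_r(\Fq)$. Pull $X'$ back along the automorphism $\varphi$ of the
scheme $X$. We get another $G$--cover whose stabilizers are $q$--groups, hence a
locally unipotent local system $L'$. Pulling back the equation shows that
$u(L')=\varphi^*u(L)$.
\end{proof}

Recall that $K_n(\Fq)$ is a torsion group \cite{Q2}.

\begin{lemma}[Rigidity]\label{rigidq}
For every $\alpha\in\pi^s_n(X_+)$, the $\ell$--primary part of
$\xi_\alpha(L)\in K_n(\Fq)$ is constant on the connected components of
$\Sigma_r\otimes\Fq$.
\end{lemma}
\begin{proof}
It suffices to treat a family $L\in\Sigma_r(R)$, where $R$ is the coordinate
ring of a smooth connected affine curve over $\Fq$. As $n\geq3$, the group
$K_n(R)$ is torsion by Harder's theorem (\cite{Ha}, \cite[VI.6]{We}). So the
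$\ell$--primary part of $\xi_\alpha(L)\in K_n(R)$ is the Bockstein of an element
of $K_{n+1}(R;\Z/\ell^\nu)$ for some $\nu$. By Suslin's rigidity theorem
(\cite{Su}, \cite[VI.1]{We}), the specialization map
$K_{n+1}(R;\Z/\ell^\nu)\to K_{n+1}(\Fq;\Z/\ell^\nu)$ is the same at all closed
points of the curve.
\end{proof}

\begin{proposition}\label{bound}
Suppose that $a=\hur(\alpha)$ annihilates $W_0H^n(X)$. Then there is an integer
$e\geq1$ which kills the $\ell$--primary part of $\xi_\alpha(L)$ for all
$q\neq\ell$ and all $L\in\Sigma_r(\Fq)$.
\end{proposition}
\begin{proof}
We choose four constants, none of which depends on $q$.
\begin{itemize}
\item Let $m\geq1$ be such that $mH_n(X,\Z)$ lies in the image of $\hur$.
\item Let $B$ bound the number of connected components of $\Sigma_r\otimes\Fq$.
It exists because $\Sigma_r$ is of finite type over $\Z$ \cite[9.7.9]{EGA}.
\item The Pontryagin dual of $H^n(X,\Q_\ell/\Z_\ell)$ is $H_n(X,\Z_\ell)$, on
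which $\varphi$ acts by transposition. By Lemma \ref{weights},
$\varphi^{B!}-1$ is invertible on the annihilator of $W_0$ in
$H_n(X,\Q_\ell)$. So there are $c\geq0$ and $a'\in H_n(X,\Z_\ell)$ with
$\ell^ca=(\varphi^{B!}-1)a'$.
\item Let $e_0$ be the product of the orders of the stable stems
$\pi_1^s,\dots,\pi_n^s$. By the Atiyah--Hirzebruch spectral sequence, $e_0$
kills the kernel of $\pi_nE\to H_n(E,\Z)$ for every connective spectrum $E$.
\end{itemize}

Fix $q$ and $u$. For every $\alpha'\in\pi_n^s(X_+)$ we have
\begin{equation}\label{pairing}
\langle u(L),\hur(\alpha')\rangle=\langle u,\hur(\xi_{\alpha'}(L))\rangle .
\end{equation}
The right side depends only on the $\ell$--primary part of $\xi_{\alpha'}(L)$.
By Lemma \ref{rigidq}, the class $m\,u(L)$ therefore depends only on the
component containing $L$. So the set of all classes $m\,u(L)$ has at most $B$
elements. By Lemma \ref{galois} it is permuted by $\varphi^*$, and hence
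$\varphi^{B!}$ fixes each of its elements. It follows that
$$\ell^cm\,\langle u(L),a\rangle=
\langle m\,u(L),(\varphi^{B!}-1)a'\rangle=0 .$$

As $u$ varies it runs through all homomorphisms
$H_n(K(\Fq),\Z)\to\Q_\ell/\Z_\ell$, and these detect $\ell$--primary torsion. By
\eqref{pairing}, $\ell^cm$ kills the $\ell$--primary part of
$\hur(\xi_\alpha(L))$. Take $e=e_0\ell^cm$.
\end{proof}

\section{Proof of the main theorems}\label{proofs}

\begin{proof}[Proof of Theorem \ref{mainA}]
(a) We apply Lemma \ref{numberfield} with $U=X$ and $S=\Hbr^n(X)$. Let $L$ be a
local system over a number field $F$, and suppose $\hur(\alpha)$ annihilates
$S$. For each embedding $\iota:F\to\C$, Corollary \ref{volumebranch} gives
$$b(\iota_*\xi_\alpha(L))=\langle b(L\otimes_\iota\C),\hur(\alpha)\rangle=0 .$$
By the injectivity of \eqref{borel}, $\xi_\alpha(L)$ is torsion. The last
assertion follows from Lemma \ref{branchlemma}.

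(b) Since $a$ may be divided by an integer, we can assume $\lambda=r_p(\xi)$
with $\xi\in K_n(\Qb)$. The Hurewicz image of $\xi$ lies in
$H_n(BGL(\Qb)^+,\Z)=H_n(BGL(\Qb),\Z)$. So there are a finite connected
simplicial complex $T$, a local system $M$ on $T$ and $a_0\in H_n(T,\Z)$ with
$\langle\hc_p(M),a_0\rangle=\lambda$. Number the vertices of $T$ from $0$ to
$N$. Let $X_T\subset\PP^N$ be the union of the coordinate subspaces
corresponding to the simplices of $T$. The map
$$\mu:X_T\longrightarrow T,\qquad
[z_0:\dots:z_N]\longmapsto\Big(|z_i|^2\big/\textstyle\sum_j|z_j|^2\Big)_i ,$$
has the continuous section $s(t)=[\sqrt{t_0}:\dots:\sqrt{t_N}]$. Take $X=X_T$,
$L=\mu^*M$ and $a=s_*a_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainB}]
The classes were constructed in \S\ref{extended}, and Proposition \ref{deligne}
compares them with the Deligne Chern classes. We apply Lemma \ref{numberfield}
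with $S=W_0H^n(X)$. Let $L$ be a locally unipotent local system of rank $r$ over
a number field $F$, and suppose $\hur(\alpha)$ annihilates $S$.

As $\pi_1U$ is finitely generated, $L$ comes from a point $L_R\in\Sigma_r(R)$,
where $R=\cO_F[1/N]$ for some multiple $N$ of $\ell$. Put
$\xi:=\xi_\alpha(L_R)\in K_n(R)$. Under any homomorphism $R\to\Fq$, the element
$\xi$ maps to $\xi_\alpha(L_R\otimes\Fq)$. By Proposition \ref{bound}, the
$\ell$--primary parts of these reductions have bounded order. By Lemma
\ref{detect}, $\xi$ is torsion. Hence so is its image $\xi_\alpha(L)\in K_n(F)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
Write $H=H^n(X,\Q)$, and let $F^\bullet$ be the Hodge filtration.

(a) The kernel of $H\otimes\C/\Q(p)\to H^{2p}_{\cD}(X,\Q(p))$ is the image of
$F^p$. By Theorem \ref{mainA} it suffices to show that this image meets
$W_0\otimes\C/\Q(p)$ in zero. Suppose $w\in W_0\otimes\C$ satisfies $w=f+v$,
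with $f\in F^p$ and $v\in H\otimes\Q(p)$. The image of $v$ in $H/W_0$ then lies
in $F^p\cap\overline{F^p}$. This intersection is zero, because $X$ is proper and
so the weights are at most $n<2p$. Thus $v\in W_0\otimes\Q(p)$, and
$f\in F^p\cap(W_0\otimes\C)=0$. So $w=v$, as required. The remaining assertions
follow from the two parts of Theorem \ref{mainA}.

For (b) and (c), recall from \cite{DB} that for projective $X$ the surjection
$H^n(X,\C)\to\mathrm{Gr}^0_FH^n(X)$ factors through $H^n(X,\cO_X)$. It is
injective on $W_0\otimes\C$. Hence $W_0\otimes\C$ injects into $H^n(X,\cO_X)$.

(b) Restrict the family to a small disc, obtaining $f:\mathcal Y\to\mathbb D$
with central fiber $X$, such that $X\to\mathcal Y$ is a homotopy equivalence.
Then $L$ and the classes in $W_0$ extend to $\mathcal Y$. As $X$ is Du Bois,
$R^nf_*\cO$ is locally free near $0$ and commutes with base change
\cite[Th\'eor\`eme 4.6]{DB}. The map of vector bundles
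$W_0\otimes\cO_{\mathbb D}\to R^nf_*\cO$ is injective on the fiber at $0$, hence
on nearby fibers. So $W_0\to H^n(\mathcal Y_t,\Q)$ is injective for small
$t\neq0$. Modulo torsion, $\hc_p(L)$ lies in $W_0\otimes\C/\Q$ by Theorem
\ref{mainA}. By the same theorem it vanishes on the normal variety
$\mathcal Y_t$. So it is zero.

(c) A variety with rational singularities is normal, and for a resolution
$\widetilde X\to X$ we have $H^n(X,\cO)=H^n(\widetilde X,\cO)$. So $W_0H^n(X)$
injects into $W_0H^n(\widetilde X)=0$. Apply Theorem \ref{mainB}.
\end{proof}

\section{An explicit cocycle and comparison with the smooth case}
\label{comparison}

\subsection{The cocycle}
When no d\'evissage is needed, the class on the branch complex can be written
down. A point $y\in X_n$ has $n+1$ images $y_0,\dots,y_n$ in the normalization
$X_0$. They all lie over one point $x\in X$.

\begin{proposition}\label{formula}
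Suppose the pullback of $L$ to $X_0$ is semisimple, and let $h$ be a harmonic
metric on it. For $y\in X_n$, consider the metrics $h_t=\sum_{i=0}^nt_ih(y_i)$
on the vector space $L_x$, for $t\in\Delta^n$. Then
$$c(y):=\int_{\Delta^n}\Tr\big((h_t^{-1}dh_t)^n\big)$$
is locally constant in $y$. It is an $n$--cocycle on the branch complex, and its
class pulls back to $b(L)$.
\end{proposition}
\begin{proof}
On $X_k$ we have $k+1$ pullbacks of $h$, all harmonic. Their convex combinations
form a smooth family $\Delta^k\to\Har(L|_{X_k})$, and these families are
compatible with faces and degeneracies. They define a point of
$\lim_k|\cM(X_k)|$ lifting the point defined by $L$. By Lemma \ref{keyform}(a),
its image under \eqref{BY} is a closed simplicial $n$--form on $\pi_0X_\bullet$.
Integrating this form over the $n$--simplices gives $c$. We conclude as in
Corollary \ref{volumebranch}.
\end{proof}

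The integral is the usual expression for the Borel cocycle on a linear simplex
of metrics; compare \cite{Ham}. For example, take $p=2$, let $T$ be a
triangulated closed oriented hyperbolic $3$--manifold, and let $M$ be given by a
lift of its holonomy to $SL_2(\C)$. The coordinate subspaces of $X_T$ intersect
in coordinate subspaces, so the \v Cech nerve of the normalization can serve as
$X_\bullet$, and the branch complex is homotopy equivalent to $T$. Thus
$\Hbr^3(X_T)$ is a line. The volume regulator of $\mu^*M$ spans its
complexification, and has period a nonzero constant times the volume of $T$. So
the subspace in Theorem \ref{mainA}(a) cannot be made smaller for this variety.

\subsection{Comparison of the methods}
If $X$ is smooth then $W_0H^n(X)=0$. In that case Theorem \ref{mainB} and
Proposition \ref{deligne} recover Reznikov's theorem and the torsion of the
Deligne Chern classes of canonical extensions proved in \cite{IS1,IS2,IS3}. The
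equivalence \eqref{dev} takes the place of the patching data and the Rees
bundles of those papers. Proposition \ref{bound} takes the place of the
deformation to a variation of Hodge structure and the hermitian argument.

The two methods of this paper give different information. The harmonic method
sees the branch cohomology, but we have applied it only to local systems defined
on all of $X$. The arithmetic method handles the boundary, but sees only the
weights. We do not know whether $W_0$ can be replaced by $\Hbr^n$ in Theorem
\ref{mainB}. In particular, torsion of the extended classes remains open for
normal $X$ with $D\neq\emptyset$ and $W_0H^n(X)\neq0$.

\appendix
\section{Detailed verifications}

\begin{lemma}\label{devissage}
Let $R$ be a field or a Dedekind domain and $T$ a connected locally contractible
space. Then \eqref{dev} is an equivalence.
\end{lemma}
\begin{proof}
Let $\mathcal A$ be the category of $R[\pi_1T]$--modules which are quotients of
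objects of $\Uni_RT$. A submodule of an object of $\Uni_RT$ is finitely
generated and torsion-free over $R$, so it again belongs to $\Uni_RT$. Hence
$\mathcal A$ is closed under submodules, quotients and finite sums, and is
abelian. Its torsion-free objects are those of $\Uni_RT$, and every object has a
resolution of length one by these. The resolution theorem \cite[\S4]{Q1} gives
$K(\Uni_RT)\simeq K(\mathcal A)$.

The powers of the augmentation ideal give each object of $\mathcal A$ a finite
filtration with trivial action on the quotients. By d\'evissage \cite[\S5]{Q1},
$K(\mathcal A)$ is the $K$--theory of finitely generated $R$--modules. This is
$K(R)$, since $R$ is regular.
\end{proof}

\begin{lemma}\label{hypercover}
Simplicial varieties as in \eqref{hyper} exist.
\end{lemma}
\begin{proof}
We use the inductive construction of split hypercovers in \cite[\S6.2]{De}. Let
$X_0$ be the normalization of $X$. Let $Z_0\to X_0$ be proper and surjective
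with $Z_0$ smooth and quasi--projective; it exists by Chow's lemma and
resolution of singularities. Suppose both objects and the map between them are
constructed up to degree $k$. Let $C_X$ and $C_Z$ be the terms of degree $k+1$
of their $k$--coskeleta over $X$.

As the nondegenerate part of $X_{k+1}$ take the normalization $X^\circ$ of the
reduced scheme of $C_X$. As the nondegenerate part of $Z_{k+1}$ take a smooth
quasi--projective variety with a proper surjection to $C_Z\times_{C_X}X^\circ$.
It maps to $X^\circ$, and it is proper and surjective over $C_Z$. The degenerate
parts are disjoint unions of copies of earlier nondegenerate parts, so they are
normal and smooth respectively.
\end{proof}

The last lemma is a special case of the results of \cite{BGK,Ba}.

\begin{lemma}\label{detect}
Let $F$ be a number field, $\ell$ an odd prime dividing $N$, and
$R=\cO_F[1/N]$. Let $\xi\in K_n(R)$ have infinite order. For every $j$ there is
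a homomorphism $R\to\Fq$, for some $q$, under which the image of $\xi$ has order
divisible by $\ell^j$.
\end{lemma}
\begin{proof}
Let $\Gamma=\pi_1^{\et}(\operatorname{Spec}R)$ and let $\chi$ be the
$\ell$--adic cyclotomic character. By Soul\'e's theorem \cite{So}, the \'etale
Chern class $K_n(R)\to H^1(\Gamma,\Z_\ell(p))$ is injective modulo torsion. Let
$x$ be a continuous cocycle representing the image of $\xi$. The group
$H^1(\chi(\Gamma),\Z_\ell(p))$ is killed by $\chi(\gamma)^p-1$ for every
$\gamma\in\Gamma$, so it is torsion. Hence $x(\gamma_0)\neq0$ for some
$\gamma_0\in\ker\chi$. Let $v$ be the valuation of $x(\gamma_0)$. The conditions
$$x(\gamma)\equiv x(\gamma_0)\pmod{\ell^{v+1}},\qquad
\chi(\gamma)\equiv1\pmod{\ell^{v+j}}$$
define a nonempty open subset of $\Gamma$. By Chebotarev's theorem it contains a
Frobenius element $\gamma$ at a maximal ideal of $R$, with residue field $k$
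say. The restriction of $x$ to $k$ is the class of $x(\gamma)$ in
$$H^1(k,\Z_\ell(p))\cong\Z_\ell/(\chi(\gamma)^p-1),$$
and this class has order at least $\ell^j$. By naturality of the Chern class,
the image of $\xi$ in $K_n(k)$ has order divisible by $\ell^j$. Finally
$K_n(k)\to K_n(\overline k)$ is injective \cite{Q2}.
\end{proof}

\end{document}
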